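\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\rt}{\mathsf r}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\serv}{\mathsf{serv}}
\newcommand{\move}{\mathsf{move}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\CE}{\mathrm{CE}}

\title{Optimal error trade-offs for MTS on general metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The randomized competitive ratio of metrical task systems (MTS) on general $n$-point metric spaces is $\Theta((\log n)^2)$. We determine the ratio when the algorithm is allowed an additive error of $\e$ times the largest cost in each task. It is
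\[
\Theta\big((\log n)^{3/2}\sqrt{\log(1/\e)}\big)\qquad\text{for } 1/n\le\e\le 1/4 .
\]
The same formula holds for chasing sets when each request may be missed with probability $\e$. We also show that the minimax regret over $T$ rounds with metric movement costs, against paths of length $P$, is $\Theta((\log n)^{3/4}\sqrt{TP})$ on worst-case spaces. The upper bounds come from mirror descent with a new multiscale regularizer. The lower bound includes, as its endpoint, a short proof of the $\Omega((\log n)^2)$ bound of Bubeck, Coester, and Rabani (2023).
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a metric space $(X,d)$ with $n\ge 4$ points and diameter $D$. An instance of the Metrical Task Systems (MTS) problem \cite{BLS92} is a sequence $\bm c=\langle c_1,\dots,c_T\rangle$ of tasks $c_t:X\to\R_+$. Starting from a given state $x_0$, an online algorithm chooses $x_t\in X$ after seeing $c_1,\dots,c_t$. It pays
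\[
\serv(\bm c):=\sum_t c_t(x_t),\qquad \move(\bm c):=\sum_t d(x_{t-1},x_t),\qquad \cost(\bm c):=\serv(\bm c)+\move(\bm c).
\]
Write $\cost^*(\bm c)$ for the least cost of any sequence of states. Algorithms may be randomized, and the input is fixed before their random choices are made. An algorithm is \emph{$\alpha$-competitive} if $\E[\cost(\bm c)]\le\alpha\cdot\cost^*(\bm c)+\beta$, where $\beta$ does not depend on $\bm c$.

The optimal ratio on the uniform metric is $\Theta(\log n)$ \cite{BLS92}. The bound $O((\log n)^2)$ for general spaces was proved in \cite{BCLL19,CL19} by running mirror descent on a random tree \cite{FRT04}. Ebrahimnejad and Lee \cite{EL21} obtained it from a regularizer defined directly on $(X,d)$. Bubeck, Coester, and Rabani \cite{BCR23} then showed that $(\log n)^2$ is the right answer in the worst case, so no regularizer can do better.

\paragraph{The price of small probabilities.}
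A competitive algorithm must react even to a task that hurts it with tiny probability. We show that this accounts for exactly a factor $\sqrt{\log n}$ of the ratio. Call an algorithm \emph{$(\alpha,\e)$-competitive} if, for some $\beta$ and all $\bm c$,
\[
\E[\cost(\bm c)]\le\alpha\cdot\cost^*(\bm c)+\e\sum_t\|c_t\|_\infty+\beta .
\]

\begin{theorem}\label{thm:mts}
On every $n$-point metric space, a single algorithm is $(\alpha,\e)$-competitive with
\[
\alpha=O\big((\log n)^{3/2}\sqrt{\log(1/\e)}\big)
\]
for all $\e\in[1/n,1/4]$. For every large $n$ there is an $n$-point space $X_n$ on which, for all $\e\in(0,1/4]$, every $(\alpha,\e)$-competitive algorithm has
\[
\alpha=\Omega\big((\log n)^{3/2}\sqrt{\min\{\log n,\log(1/\e)\}}\big).
\]
\end{theorem}

For $\e<1/n$ the lower bound is matched by \cite{BCLL19}, so the whole trade-off is determined. In particular, inputs with $\sum_t\|c_t\|_\infty=O(\cost^*(\bm c))$ admit the ordinary ratio $O((\log n)^{3/2})$. Forcing the ratio $(\log n)^2$ requires $\sum_t\|c_t\|_\infty\ge n^{\Omega(1)}\cost^*(\bm c)$.

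The second result involves no error in the cost. In \emph{set chasing}, the requests are nonempty sets $A_t\subseteq X$ and only movement is charged. Call an algorithm \emph{$\e$-reliable} if $\Pr[x_t\in A_t]\ge1-\e$ for every input and every $t$. It is compared with the shortest offline path that serves \emph{all} requests. One can view this as resource augmentation: a fractional algorithm of total mass $1/(1-\e)$ must put unit mass on each request.

\begin{theorem}\label{thm:sets}
For $\e\in[1/n,1/4]$, every $n$-point metric space admits an $\e$-reliable set chasing algorithm with competitive ratio $O((\log n)^{3/2}\sqrt{\log(1/\e)})$. On $X_n$ this is optimal up to a constant factor.
\end{theorem}

The third result concerns online learning. Given $T$ tasks with values in $[0,1]$, the \emph{regret against length $P$} is $\E[\cost(\bm c)]$ minus the least service cost of an offline path whose movement is at most $P$.

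\begin{theorem}\label{thm:regret}
Suppose that $P\ge12D$ and $T\ge P(\log n)^{3/2}$. On every $n$-point metric space there is an algorithm with regret $O((\log n)^{3/4}\sqrt{TP})$ against length $P$. On $X_n$, every algorithm has regret $\Omega((\log n)^{3/4}\sqrt{TP})$ on some input.
\end{theorem}

The guarantees of \cite{CL19,EL21} give $O(\log n\cdot\sqrt{TP})$. If all nonzero distances are at least $1$, as they are in $X_n$, then acting one step late adds at most the movement cost. In that case Theorem~\ref{thm:regret} also holds when $x_t$ must be chosen before $c_t$ is seen. All three lower bounds are for worst-case spaces; we do not determine the trade-off on each individual space.

\paragraph{Methods and earlier work.}
We run mirror descent on the conditional probabilities of a tree, as in \cite{CL19}. The tree contains many copies of each point, an idea of Bartal and Mendel \cite{BM04}. Its nodes come from greedy nets weighted by the sizes of balls, as in \cite{EL21}.

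In those analyses, each of about $\log n$ levels contributes movement proportional to the service cost. But the conditional expected cost along a random root--leaf path is a martingale, and a level only needs to react to its increment. Summing the increments by Cauchy--Schwarz and the chain rule for entropy saves a square root; compare Neyman's bound on the variation of martingales \cite{Ney13}. Two changes make this work. We replace the constant noise term in the entropy of \cite{CL19,EL21} by one that vanishes like a square root. We also lift offline paths to the tree in a way that controls their length weighted by information. A different power-type multiscale regularizer is used for tree exploration in \cite{CM26}.

Our lower bounds use the diamond graphs of \cite{BCR23} and their mechanism, in which two parallel routes advance at random rates. We add an amplitude parameter and express the tasks as products over scales. This reduces the online side of the proof to one charging lemma. For the regret bound we use a product with imaginary coefficients, in the manner of Salem and Zygmund \cite{SZ47}. Other connections between MTS and regret appear in \cite{BB00,DM19,KLM17}.

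All logarithms are natural, and all implicit constants are universal.

\section{A multiscale entropy with square-root noise}

\paragraph{Marked trees.}
A \emph{marked tree over $X$} is a finite tree $\cT$ with root $\rt$ and the following data.
\begin{itemize}
\item Each leaf $\gamma$ has a label $\bar\gamma\in X$. We identify $\gamma$ with the set of non-root nodes on the path from $\rt$ to $\gamma$.
\item Each internal node $u$ has a length $\omega_u>0$, and $\omega_v\le\omega_u/13$ for every internal child $v$ of $u$.
\item Each non-root node $v$ has a weight $\theta_v>0$, and $\sum_{v\prec u}\theta_v=1$ for every internal node $u$.
\end{itemize}
Here $v\prec u$ means that $v$ is a child of $u$. Following \cite{EL21}, the \emph{information depth} of $\cT$ is
\[
\Delta:=\max_\gamma\sum_{v\in\gamma}\log(1/\theta_v).
\]

\paragraph{The regularizer.}
The state of the algorithm is a probability vector $(p_v)_{v\prec u}$ at each internal node $u$. Let $F_u$ be the product of the $p_v$ along the path from $\rt$ to $u$. Then $F$ gives a distribution on the leaves, and we let $\mu$ be the law of the label. For a parameter $\kappa>0$, the regularizer at $u$ is
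\[
\frac{\omega_u}{\kappa}\sum_{v\prec u}\int_0^{p_v}2\log\big(1+\sqrt{s/\theta_v}\big)\,ds .
\]
We will work with the derivative of the $v$th summand and its inverse second derivative:
\[
z_v:=2\log\big(1+\sqrt{p_v/\theta_v}\big),\qquad p_v=\theta_v\big(e^{z_v/2}-1\big)^2,\qquad \rho_v:=\frac{dp_v}{dz_v}=p_v+\sqrt{p_v\theta_v}.
\]
The variable $z_v$ is bounded, as it is for the noisy entropy of \cite{CL19,EL21}. The new feature is that $\rho_v$ vanishes with $p_v$. Precisely,
\begin{equation}\label{eq:ranges}
0\le z_v\le\log(4/\theta_v),\qquad 1\le\sum_{v\prec u}\rho_v\le2 .
\end{equation}

\subsection{Mirror descent dynamics}

Let $c:[0,T]\to\R_+^X$ be a piecewise constant cost path. Put $\hat c_\gamma:=c(\bar\gamma)$ at the leaves, and at internal nodes put
\[
\hat c_u:=\sum_{v\prec u}p_v\hat c_v,\qquad \beta_u:=\frac{\sum_{v\prec u}\rho_v\hat c_v}{\sum_{v\prec u}\rho_v}.
\]
Thus $\hat c_\rt=\langle c,\mu\rangle$. Starting from $p=\theta$, we let, for $v\prec u$,
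\begin{equation}\label{eq:z}
\dot z_v=\frac{\kappa}{\omega_u}\cdot\begin{cases}\beta_u-\hat c_v& z_v>0,\\ (\beta_u-\hat c_v)_+& z_v=0.\end{cases}
\end{equation}
Since $\rho_v=0$ when $z_v=0$, in both cases we have
\begin{equation}\label{eq:p}
\dot p_v=\frac{\kappa}{\omega_u}\,\rho_v(\beta_u-\hat c_v),
\end{equation}
and so $\sum_{v\prec u}p_v$ stays equal to $1$.

A bounded Lipschitz vector field projected onto an orthant has a unique absolutely continuous solution from each initial point \cite{DN93}. The field $\frac{\kappa}{\omega_u}(\beta_u-\hat c_v)$ is smooth in $z$ near the compact invariant set of states, so this applies after a cutoff. Derivatives in time are understood almost everywhere.

Let $M$ be the length of the curve $\mu(t)$ in the $L^1$ transportation metric of $(X,d)$, and define
\[
S:=\int_0^T\langle c(t),\mu(t)\rangle\,dt,\qquad V:=\int_0^T\|c(t)\|_\infty\,dt .
\]
For a piecewise constant offline path in $X$, write $S^*$ and $M^*$ for its service and movement costs.

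\subsection{Metric compatibility}

Call $\cT$ \emph{expanding} if the labels of any two leaves below $u$ are within distance $\omega_u$. For $v\prec u$, set
\[
\ell_v:=\omega_u\big(3+\log(1/\theta_v)\big).
\]
Call $\cT$ \emph{$L$-Lipschitz} if every sequence $x_0,\dots,x_m\in X$ lifts to leaves $\gamma_0,\dots,\gamma_m$, with $\bar\gamma_t=x_t$, such that
\begin{equation}\label{eq:lip}
\sum_{v\in\gamma_0}\ell_v+\sum_{t=1}^m\ \sum_{v\in\gamma_t\setminus\gamma_{t-1}}\ell_v\le L\Big(\omega_\rt+\sum_{t=1}^md(x_{t-1},x_t)\Big).
\end{equation}
The factor $\log(1/\theta_v)$ makes this stronger than the corresponding notion in \cite{EL21}. The upper bounds rest on two theorems, proved in Sections~\ref{sec:analysis} and~\ref{sec:tree}, respectively.

\begin{theorem}\label{thm:dyn}
Let $\cT$ be an expanding, $L$-Lipschitz marked tree with information depth $\Delta$. For every cost path and every offline path, the dynamics \eqref{eq:z} satisfy
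\begin{align}
S&\le S^*+\frac L\kappa\,(M^*+\omega_\rt),\label{eq:S}\\
M&\le\kappa S\Big(8\log(V/S)+60\sqrt{\Delta\log(V/S)}\Big)+3\omega_\rt ,\label{eq:M}
\end{align}
where the first term in \eqref{eq:M} is read as $0$ if $S=0$.
\end{theorem}

\begin{theorem}\label{thm:tree}
Every $n$-point metric space has an expanding, $O(\log n)$-Lipschitz marked tree with $\Delta\le2\log n$ and $\omega_\rt=12D$.
\end{theorem}

\section{Construction of a compatible tree over $(X,d)$}\label{sec:tree}

\subsection{Hierarchical nets}

Let $r_k:=13^{-k}D$, and let $m_k(x)$ be the number of points in the closed ball $B(x,r_k)$. Choose $K$ so that $6r_K$ is less than the minimum distance in $X$.

For $0\le k\le K$, scan the points in nonincreasing order of $m_k$, and keep a point if it is at distance more than $2r_k$ from all points kept so far. Call the resulting set $N_k$. Then $|N_0|=1$ and $N_K=X$, and the balls $B(y,r_k)$ with $y\in N_k$ are disjoint. Moreover, every $x\in X$ is within $2r_k$ of some $y\in N_k$ with $m_k(y)\ge m_k(x)$.

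Say that $y\in N_k$ \emph{covers $x$ at level $k$} if $d(x,y)\le6r_k$ and $m_k(y)\ge m_k(x)$. Given $a\in X$, apply the last property to a maximizer of $m_k$ on $B(a,2r_k)$. This produces a point $y_k(a)\in N_k$ such that
\begin{equation}\label{eq:landmark}
y_k(a)\text{ covers every point of }B(a,2r_k)\text{ at level }k.
\end{equation}

The leaves of $\cT$ are the sequences $(y_0,\dots,y_K)$ for which there is a point $x$ that each $y_k$ covers at level $k$. Necessarily $x=y_K$, and this is the label of the leaf. The nodes at depth $k$ are the prefixes $(y_0,\dots,y_k)$ of leaves, and the internal ones have length $12r_k$. Every label below such a node is within $6r_k$ of $y_k$, so $\cT$ is expanding. For a node $v=(y_0,\dots,y_k)$ with $k\ge1$, take $\theta_v$ proportional to $m_k(y_k)$ among the siblings of $v$.

Define $g_k(x):=\log(m_{k-2}(x)/m_k(x))\ge0$. These quantities telescope:
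\begin{equation}\label{eq:growth}
\sum_{k=1}^Kg_k(x)\le2\log n\qquad\forall x\in X.
\end{equation}

\begin{lemma}\label{lem:growth}
Let $1\le k\le K$.
\begin{enumerate}
\item If $x$ labels a leaf below a node $v$ at depth $k$, then $\log(1/\theta_v)\le g_k(x)$.
\item If two distinct points of $N_k$ cover $x$ at level $k$, then $g_k(x)\ge\log2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $v=(y_0,\dots,y_k)$, and let $y'$ be the last coordinate of $v$ or of one of its siblings. The points $y'$ and $y_{k-1}$ cover a common point, so
\[
d(x,y')\le6r_{k-1}+(6r_{k-1}+6r_k).
\]
Hence the disjoint balls $B(y',r_k)$ lie in $B(x,r_{k-2})$. This gives $\theta_v\ge m_k(y_k)/m_{k-2}(x)\ge m_k(x)/m_{k-2}(x)$.

For the second claim, the $r_k$-balls around the two points are disjoint, lie in $B(x,7r_k)$, and each contain at least $m_k(x)$ points.
\end{proof}

By \eqref{eq:growth} and Lemma~\ref{lem:growth}, we have $\Delta\le2\log n$. In particular $\cT$ has at most $n^2$ leaves.

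\subsection{Distortion analysis}

The next lemma completes the proof of Theorem~\ref{thm:tree}.

\begin{lemma}
The tree $\cT$ is $O(\log n)$-Lipschitz.
\end{lemma}

\begin{proof}
Fix $x_0,\dots,x_m$. Put $d_t:=d(x_{t-1},x_t)$ and $s_t:=s_0+d_1+\dots+d_t$, where $s_0$ is uniform in $[0,r_0)$. Say that step $t$ \emph{ticks} at level $k$ if $(s_{t-1},s_t]$ contains a multiple of $r_k$. This has probability at most $d_t/r_k$, and it implies a tick at every level $i\ge k$.

Let $a_k(t):=x_{t'}$, where $t'\le t$ is the last step that ticked at level $k$, or $t'=0$ if there is none. Then $d(a_k(t),x_t)<r_k$. By \eqref{eq:landmark},
\[
\gamma_t:=\big(y_0(a_0(t)),\dots,y_K(a_K(t))\big)
\]
is a leaf with label $x_t$.

Suppose that $\gamma_t\ne\gamma_{t-1}$, and let $k\ge1$ be the first coordinate where they differ. Step $t$ ticks at all levels $i\ge k$, and Lemma~\ref{lem:growth} gives
\[
\sum_{v\in\gamma_t\setminus\gamma_{t-1}}\ell_v\le\sum_{i\ge k}12r_{i-1}\big(3+g_i(x_t)\big)=O\Big(r_k+\sum_{i\ge k}r_ig_i(x_t)\Big).
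\]
If $d_t<r_k$, then $d(a_k(t-1),x_t)<2r_k$. The old and new $k$th coordinates then both cover $x_t$, and so $g_k(x_t)\ge\log2$. Thus in all cases $r_k\le d_t+r_kg_k(x_t)/\log2$. It follows that
\[
\E\sum_{v\in\gamma_t\setminus\gamma_{t-1}}\ell_v
=O\Big(d_t+\sum_{i=1}^K\Pr[t\text{ ticks at level }i]\,r_ig_i(x_t)\Big)=O(d_t\log n),
\]
where the last step uses \eqref{eq:growth}. Also $\sum_{v\in\gamma_0}\ell_v=O(\omega_\rt\log n)$ for every $s_0$. Some value of $s_0$ therefore satisfies \eqref{eq:lip} with $L=O(\log n)$.
\end{proof}

\section{Algorithm and competitive analysis}\label{sec:analysis}

We first prove Theorem~\ref{thm:dyn}. Both of its bounds use the potential
\[
\Psi_u:=\sum_{v\prec u}\int_0^{z_v}\theta_v\big(e^{s/2}-1\big)^2\,ds .
\]
The $v$th summand has derivative $p_v\le\rho_v$ with respect to $z_v$, so it is at most $p_v$. Together with \eqref{eq:z}, this gives
\begin{equation}\label{eq:psi}
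0\le\Psi_u\le1,\qquad \dot\Psi_u=\sum_{v\prec u}p_v\dot z_v=\frac{\kappa}{\omega_u}(\beta_u-\hat c_u).
\end{equation}

\subsection{Bounding the service cost}

For $v\prec u$, define
\[
\mathbb D_v:=\frac{\omega_u}{\kappa}\big(\Psi_u+\log(4/\theta_v)-z_v\big).
\]
Up to an additive constant, this is the Bregman divergence at $u$ between the point mass on $v$ and $p$. By \eqref{eq:ranges} and \eqref{eq:psi}, we have $0\le\mathbb D_v\le\ell_v/\kappa$. By \eqref{eq:z} and \eqref{eq:psi},
\[
\dot{\mathbb D}_v\le(\beta_u-\hat c_u)-(\beta_u-\hat c_v)=\hat c_v-\hat c_u .
\]
Summing along a leaf $\gamma$ shows that $\mathbb D(\gamma):=\sum_{v\in\gamma}\mathbb D_v$ has derivative at most $c(\bar\gamma)-\langle c,\mu\rangle$.

Now lift the offline path as in \eqref{eq:lip}, and follow $\mathbb D$ at the current leaf. It starts at no more than $\kappa^{-1}\sum_{v\in\gamma_0}\ell_v$. When the leaf changes from $\gamma$ to $\gamma'$, it increases by at most $\kappa^{-1}\sum_{v\in\gamma'\setminus\gamma}\ell_v$. Since it is never negative, integrating in time proves \eqref{eq:S}.

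\subsection{Bounding the movement cost}

For each internal node $u$, let
\[
f_u:=\sum_{v\prec u}(\dot p_v)_+=\sum_{v\prec u}(-\dot p_v)_+,\qquad a_u:=\sum_{v\prec u}\rho_v(\hat c_u-\hat c_v)_+ .
\]
The first step is to show that only children cheaper than average need to be counted. Sums over $u$ range over internal nodes.

\begin{lemma}\label{lem:amortize}
It holds that $M\le4\kappa\int_0^T\sum_uF_ua_u\,dt+3\omega_\rt$.
\end{lemma}

\begin{proof}
The change of probabilities at $u$ moves mass at rate $F_uf_u$ among the leaves below $u$. Since $\cT$ is expanding, the speed of $\mu$ is at most $\mathcal M:=\sum_uF_u\omega_uf_u$.

By \eqref{eq:ranges} and the definition of $\beta_u$, we have $(\hat c_u-\beta_u)_+\le a_u$. Therefore \eqref{eq:p} gives
\[
\frac{\omega_uf_u}{\kappa}=\sum_{v\prec u}\rho_v(\beta_u-\hat c_v)_+\le a_u+2(\beta_u-\hat c_u)_+\le3a_u+2(\beta_u-\hat c_u).
\]
Put $\Psi:=\sum_uF_u\omega_u\Psi_u$, which lies in $[0,\frac{13}{12}\omega_\rt]$. Using \eqref{eq:psi},
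\[
\mathcal M\le3\kappa\sum_uF_ua_u+2\sum_uF_u\omega_u\dot\Psi_u\le3\kappa\sum_uF_ua_u+2\dot\Psi+2\sum_u\omega_u(-\dot F_u)_+ .
\]
The change at a node $w$ removes mass at total rate $F_wf_w$ from the nodes $i$ levels below it, and these have length at most $13^{-i}\omega_w$. Hence $\sum_u\omega_u(-\dot F_u)_+\le\mathcal M/12$. We conclude that $\frac56\mathcal M\le3\kappa\sum_uF_ua_u+2\dot\Psi$, and it remains to integrate.
\end{proof}

The square-root noise is chosen to make the following inequality true. Write
\[
\KL(q\,\|\,p):=\sum_vq_v\log(q_v/p_v),\qquad \CE(q,\theta):=\sum_vq_v\log(1/\theta_v).
\]

\begin{lemma}\label{lem:local}
Let $p,q,\theta$ be probability vectors on a finite set, where $\theta>0$ and $q_v=0$ whenever $p_v=0$. Then
\[
\sum_{v:\,p_v>0}\big(1+\sqrt{\theta_v/p_v}\big)(p_v-q_v)_+\le2\,\KL(q\,\|\,p)+15\sqrt{\KL(q\,\|\,p)\,\CE(q,\theta)}.
\]
\end{lemma}

\begin{proof}
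Let $H^2:=\sum_v(\sqrt{p_v}-\sqrt{q_v})^2$, and recall the standard bound $H^2\le\KL(q\,\|\,p)$. Let $o$ maximize $\theta$, and put $\zeta:=\max\{1-q_o,1-\theta_o\}$. We have $\CE(q,\theta)\ge\sum_vq_v(1-\theta_v)$, and $\theta_v\le1/2$ for $v\ne o$. Hence $\zeta\le2\,\CE(q,\theta)$.

Let $t_v$ be the $v$th term of the sum, taken to be $0$ if $p_v=0$, and let $e_v:=(\sqrt{p_v}-\sqrt{q_v})_+$. Then
\[
t_v\le2\big(\sqrt{p_v}+\sqrt{\theta_v}\big)e_v=2e_v^2+2\big(\sqrt{q_v}+\sqrt{\theta_v}\big)e_v .
\]
By Cauchy--Schwarz, $\sum_{v\ne o}t_v\le2H^2+4H\sqrt\zeta$.

It remains to bound $t_o$. If $q_o<1/2$, then $\zeta>1/2$ and $t_o\le4e_o\le6H\sqrt\zeta$. If $q_o\ge1/2$, we may assume that $p_o>q_o$, and then
\[
t_o\le(1+\sqrt2)\sum_{v\ne o}(q_v-p_v)\le(1+\sqrt2)\sum_{v\ne o}2\sqrt{q_v}\,\big|\sqrt{q_v}-\sqrt{p_v}\big|\le5H\sqrt\zeta .
\]
The total is at most $2H^2+10H\sqrt\zeta$, and $10\sqrt2\le15$.
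\end{proof}

\begin{proof}[Proof of \eqref{eq:M}]
Fix a time, and let $s:=\hat c_\rt$. Nodes with $F_u\hat c_u=0$ have $F_ua_u=0$ and can be ignored, so assume that $s>0$.

Tilt the distribution on leaves by the cost, setting $Q_u:=F_u\hat c_u/s$. Under $Q$, the conditional probability of $v\prec u$ is $q_v=p_v\hat c_v/\hat c_u$. Therefore $a_u/\hat c_u$ is exactly the sum in Lemma~\ref{lem:local}. Let $\KL_u$ and $\CE_u$ be the quantities of that lemma at $u$. The chain rule gives
\begin{align*}
\sum_uQ_u\KL_u&=\sum_\gamma Q_\gamma\log\frac{c(\bar\gamma)}{s}\le\log\frac{\|c\|_\infty}{s},\\
\sum_uQ_u\CE_u&=\sum_\gamma Q_\gamma\sum_{v\in\gamma}\log\frac1{\theta_v}\le\Delta .
\end{align*}
By Lemma~\ref{lem:local} and Cauchy--Schwarz,
\[
\sum_uF_ua_u\le2s\log\frac{\|c\|_\infty}{s}+15s\sqrt{\Delta\log\frac{\|c\|_\infty}{s}} .
\]
Jensen's inequality gives $\int s\log(\|c\|_\infty/s)\,dt\le S\log(V/S)$. Another application of Cauchy--Schwarz gives $\int s\sqrt{\log(\|c\|_\infty/s)}\,dt\le S\sqrt{\log(V/S)}$. Now apply Lemma~\ref{lem:amortize}.
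\end{proof}

\subsection{Proofs of the upper bounds}

For $\delta\in(0,1/2]$, write $\phi(\delta):=\sqrt{\log(1/\delta)}+\log(1/\delta)/\sqrt{\log n}$.

\begin{corollary}\label{cor:master}
There is a constant $C\ge1$ with the following property. For every $n$-point metric space and $\eta>0$, there are dynamics that satisfy, for all offline paths and all $\delta\in(0,1/2]$,
\[
S\le S^*+\eta(M^*+12D),\qquad M\le\frac{C(\log n)^{3/2}}{\eta}\big(\phi(\delta)S+\delta V\big)+36D .
\]
\end{corollary}

\begin{proof}
Use the tree of Theorem~\ref{thm:tree} with $\kappa=L/\eta$. Since $\log y\le y$, we have
\[
S\log(V/S)\le S\log(1/\delta)+\delta V .
\]
Consequently $S\sqrt{\log(V/S)}\le S\sqrt{\log(1/\delta)}+(S+\delta V)/2$. Substitute both bounds into \eqref{eq:M}.
\end{proof}

Any sequence of distributions computed online can be realized by a randomized algorithm, by sampling each state from an optimal coupling with the previous one. To serve a task $c_t$, run the dynamics with cost $c_t$ for one unit of time. Then play the distribution from that interval that minimizes $\langle c_t,\mu\rangle$. This gives
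\[
\E[\serv]\le S,\qquad \E[\move]\le M+D,\qquad V=\sum_t\|c_t\|_\infty .
\]

\begin{proof}[Upper bound in Theorem~\ref{thm:mts}]
Take $\eta=(\log n)^{3/2}$, which does not depend on $\e$. Then $S\le\eta(\cost^*+12D)$. With $\delta=\e/C$, the total cost is at most $(1+C\phi(\delta))S+\e V+37D$. Finally, $\phi(\delta)=O(\sqrt{\log(1/\e)})$ for $\e\in[1/n,1/4]$.
\end{proof}

\begin{proof}[Upper bound in Theorem~\ref{thm:sets}]
Take $\eta=1$. On the request $A_t$, run the dynamics with cost $\bm 1_{X\setminus A_t}$ until $\mu(X\setminus A_t)\le\e$, and play the resulting distribution. While the dynamics run, we have $\langle c,\mu\rangle>\e$ and $\|c\|_\infty=1$, so $\e V\le S$. An offline path that serves every request has $S^*=0$, so $S\le M^*+12D$ at all times. In particular, every run ends. Now apply Corollary~\ref{cor:master} with $\delta=\e$.
\end{proof}

\begin{proof}[Upper bound in Theorem~\ref{thm:regret}]
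Here $S\le V\le T$. With $\delta=1/2$, the regret is at most
\[
2\eta P+O\big((\log n)^{3/2}T/\eta\big)+37D .
\]
Take $\eta=(\log n)^{3/4}\sqrt{T/P}$.
\end{proof}

\section{Lower bounds}

\subsection{Diamond graphs and random schedules}

Let $G_0$ be an edge of length $1$, whose endpoints are its terminals. The graph $G_j$ consists of a \emph{left} and a \emph{right side} joined in parallel between two terminals. Each side is a series of three copies of $G_{j-1}$, called \emph{first}, \emph{middle} and \emph{last}. Thus $G_j$ has $6^j$ edges, and its terminals are at distance $3^j$.

Let $h:=\lfloor\log_6n\rfloor$, and let $X$ be the set of midpoints of the edges of $G_h$, with the shortest-path metric. Its diameter lies between $3^h-1$ and $3^h$. To form $X_n$, attach $n-6^h$ further points to one point of $X$ by edges of length $1$, and give them the same costs as that point. Collapsing them does not increase the cost of any algorithm, so for MTS and regret we may work in $X$.

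A \emph{block} of rank $j$ is one of the copies of $G_j$ in this construction, and its \emph{ancestors} are the blocks that strictly contain it. For a block $B$ of rank $j\ge1$, its four first and last sub-blocks are its \emph{buffers}. Define a continuous function $\sigma_B$ on the metric graph $G_h$ as follows:
\begin{itemize}
\item it equals $1$ on the left middle sub-block and $-1$ on the right middle sub-block;
\item it equals $0$ outside $B$ and at the terminals of $B$;
\item on each buffer, it is an affine function of the distance from a terminal of that buffer.
\end{itemize}
Then $|\sigma_B|\le1$. Its slope is $3^{-(j-1)}$ on the buffers of $B$ and $0$ elsewhere.

\paragraph{Running a block.}
Fix an amplitude $a\in[0,1/2]$, and let $\xi_{B,i}$ be independent uniform signs. A block $B$ of rank $j$ is \emph{run with budget $b$} while its own clock goes from $0$ to $b$. If $j=0$, nothing else happens.

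If $j\ge1$, the interval $[b/3,b/2)$ on this clock is the \emph{window} of $B$. It is split into $N$ equal \emph{pieces}, where $N$ is a function of $j$ and $b$ specified later. Set $\xi_B:=\xi_{B,i}$ during the $i$th piece, and $\xi_B:=0$ at all other times, including when $B$ is not running.

The left and right sides have clocks that start at $0$ and advance at rates $1+a\xi_B$ and $1-a\xi_B$, respectively, relative to the clock of $B$. Each side runs its three sub-blocks in order on its own clock. The first and middle sub-blocks get budget $b/3$. The last gets budget $b/3+Y_B$ on the left and $b/3-Y_B$ on the right, where
\[
Y_B:=\frac{ab}{6N}\sum_{i=1}^N\xi_{B,i}.
\]
Thus $|Y_B|\le b/12$, and both sides finish when $B$ does. Throughout the window, both side clocks lie in $[b/3,7b/12]$. So \emph{only the middle sub-blocks run during the window}, and $Y_B$ is known before the last sub-blocks start.

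A \emph{round} is a run of $G_h$ whose clock is real time. The input consists of independent rounds with the same budget. The budget of a block and the real-time intervals of its pieces depend only on the signs of its ancestors. While $B$ runs, its clock advances relative to real time at the rate
\begin{equation}\label{eq:rate}
R_B=\prod_{B'\supsetneq B}\big(1+a\,\xi_{B'}\sigma_{B'}(x)\big),\qquad x\in B,
\end{equation}
and this product does not depend on the choice of $x$.

The cost $c(t,x)$ will be a function of $x$ and the current values $\xi_B(t)$. We cut time whenever a run or a piece starts or ends, and optionally at all integers. Each resulting interval gives one task, namely its length times its cost vector. The sign of a piece has no effect on the tasks before that piece.

\begin{lemma}\label{lem:online}
Suppose that, for a constant $m$ and all $t$ and $x$,
\[
c(t,x)\ge m+\sum_BW_B(t)\,\xi_B(t)\,\sigma_B(x),
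\]
where each function $W_B$ depends only on the signs of the ancestors of $B$. Suppose also that $\int_I|W_B|\,dt\le3^{j-1}$ for every piece $I$ of every block $B$ of rank $j$. Then the expected cost of every online algorithm is at least $m$ times the total duration.
\end{lemma}

\begin{proof}
Let $x(t)$ be the state of the algorithm. For a piece $I$ of $B$ with sign $\xi_I$, let $x_I$ be the state in which the last task before $I$ was served. The piece contributes $\xi_I\int_IW_B(t)\sigma_B(x(t))\,dt$ to our lower bound on the service cost.

If we replace $x(t)$ by $x_I$, this contribution has mean zero, because flipping $\xi_I$ changes none of $I$, $W_B$ and $x_I$. The replacement changes the contribution by at most
\[
3^{j-1}\sum|\sigma_B(x)-\sigma_B(x')|,
\]
where the sum is over the moves $x\to x'$ made during $I$, including a move at its start.

At any given time, the blocks that are in their windows have edge-disjoint buffers. Indeed, if one such block contains another, then it contains it in a middle sub-block. Following a shortest path from $x$ to $x'$ therefore gives
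\[
\sum_{B:\ \xi_B(t)\ne0}3^{\mathrm{rank}(B)-1}|\sigma_B(x)-\sigma_B(x')|\le d(x,x').
\]
So the total effect of all replacements is at most the movement cost.
\end{proof}

Choosing one side in every block selects a shortest path between the terminals of $G_h$. Its $3^h$ edges run one after another and fill the round. Our offline players make such a choice and always occupy the running edge of their path. Including the move to the first edge, they move at most $2\cdot3^h$ per round.

\subsection{The additive error}

\begin{proof}[Lower bound in Theorem~\ref{thm:mts}]
Set
\[
\bar c:=\frac1{2\e}\ge2,\qquad a:=\min\Big\{\frac12,\sqrt{\frac{\log\bar c}{h}}\Big\}\ge\frac1{2\sqrt h},\qquad\lambda_0:=\frac{ah^2}{512^2}.
\]
Each round has budget $\lambda_0 3^h$. A block of rank $j$ and budget $b$ has \emph{load} $\lambda:=b/3^j$, and it uses $N:=\lceil a\lambda/2\rceil$ pieces. The cost is
\[
c(t,x):=\min\Big\{\bar c,\ \prod_B\big(1+a\,\xi_B(t)\sigma_B(x)\big)\Big\}.
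\]

\medskip\noindent\emph{The online cost.}
Define functions on $\R_+$ by $U_0(y):=\min\{\bar c,y\}$ and
\[
U_j(y):=\tfrac12\big[U_{j-1}((1+a)y)+U_{j-1}((1-a)y)\big].
\]
By induction they are concave, nondecreasing and $1$-Lipschitz. Let
\[
W_j(y):=\tfrac12\big[U_{j-1}((1+a)y)-U_{j-1}((1-a)y)\big]\in[0,ay].
\]
Concavity gives
\[
U_{j-1}((1+az)y)\ge U_j(y)+zW_j(y)\qquad\forall z\in[-1,1].
\]
Apply this to the blocks containing $x$, one rank at a time, and use \eqref{eq:rate}. We obtain the inequality in Lemma~\ref{lem:online} with $m=U_h(1)$ and $W_B=W_j(R_B)$ for $B$ of rank $j$. For a piece $I$ of $B$,
\[
\int_IW_B\,dt\le a\int_IR_B\,dt=\frac{ab}{6N}\le3^{j-1},
\]
so the lemma applies. Since $U_0(y)\ge y-y^2/(4\bar c)$ and $a^2h\le\log\bar c$, we have
\[
U_h(1)\ge1-\frac{(1+a^2)^h}{4\bar c}\ge\frac34 .
\]
Every algorithm therefore pays at least $\frac34\lambda_03^h$ per round in expectation. The error allowance per round is at most $\e\bar c\lambda_03^h=\frac12\lambda_03^h$.

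\medskip\noindent\emph{The offline cost.}
In every block, choose a side whose last sub-block has budget $b/3-|Y_B|$. By \eqref{eq:rate}, the cost at a running edge is at most the rate of its clock. So the service cost paid at an edge is at most its load. We show that a uniformly random edge of the chosen path has expected load $O(1)$.

Sample this edge by descending from $G_h$, choosing the first, middle or last sub-block uniformly at each of $h$ steps. The first and middle choices preserve the load $\lambda$. The last choice replaces it by
\[
\lambda-\frac{a\lambda}{2N}\Big|\sum_{i=1}^N\xi_{B,i}\Big| .
\]
Call a step \emph{good} if the last sub-block is chosen and $|\sum_i\xi_{B,i}|\ge\sqrt N/2$. By the Paley--Zygmund inequality, each step is good with probability at least $\frac13\cdot\frac3{16}=\frac1{16}$, conditionally on the earlier steps. By the Chernoff bound, there are at least $h/32$ good steps, except with probability $e^{-h/128}$.

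If $\lambda>2/a$, then $N\le a\lambda$. A good step then lowers $\lambda$ by at least $\sqrt{a\lambda}/4$, and hence lowers $\sqrt\lambda$ by at least $\sqrt a/8$. Since $\sqrt{\lambda_0}=h\sqrt a/512$, there are at most $h/64$ good steps of this kind. If $\lambda\le2/a$, then $N=1$, and a good step multiplies $\lambda$ by $1-a/2$. The expected final load is therefore at most
\[
\lambda_0e^{-h/128}+\frac2a\,e^{-ah/128}=O(1),
\]
where we used $a\ge1/(2\sqrt h)$. The expected offline cost is thus $O(3^h)$ per round.

Letting the number of rounds tend to infinity shows that an $(\alpha,\e)$-competitive algorithm has
\[
\alpha=\Omega(\lambda_0)=\Omega\big(h^{3/2}\sqrt{\min\{h,\log(1/\e)\}}\big).\qedhere
\]
\end{proof}

An $\alpha$-competitive algorithm is $(\alpha,\e)$-competitive for every $\e$. The case $a=1/2$ thus recovers the $\Omega((\log n)^2)$ bound for MTS of \cite{BCR23}.

\subsection{Set chasing}

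The lower bound in Theorem~\ref{thm:sets} follows from Theorem~\ref{thm:mts} and a standard use of the work function.

\begin{lemma}
On any finite metric space, an $\e$-reliable, $\alpha$-competitive set chasing algorithm yields a $(2\alpha+1,\e)$-competitive MTS algorithm.
\end{lemma}

\begin{proof}
Define $w_0:=d(x_0,\cdot)$ and
\[
w_t(x):=\min_y\big[w_{t-1}(y)+c_t(y)+d(y,x)\big].
\]
These functions are $1$-Lipschitz and nondecreasing in $t$, and $\min w_T=\cost^*$. Request the sets
\[
A_t:=\{x:w_t(x)=w_{t-1}(x)+c_t(x)\},
\]
and follow the set chasing algorithm.

Every minimizer $y$ in the definition of $w_t(x)$ lies in $A_t$, because $w_t(x)\le w_t(y)+d(y,x)$. Tracing minimizers backward gives an optimal MTS solution that serves all the sets. Hence $\E[\move]\le\alpha\cdot\cost^*+\beta$. Moreover,
\[
c_t(x_t)\le w_t(x_t)-w_{t-1}(x_t)+\|c_t\|_\infty\bm1_{\{x_t\notin A_t\}} .
\]
Summing over $t$ and using the Lipschitz property gives
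\[
\E[\serv]\le\cost^*+D+\E[\move]+\e\sum_t\|c_t\|_\infty .\qedhere
\]
\end{proof}

\subsection{Regret}

\begin{proof}[Lower bound in Theorem~\ref{thm:regret}]
Take $a=0$, so that all clocks run at the rate of real time. Let $s:=h^{-1/2}$ and $q:=\lfloor\sqrt h\rfloor$. Let $N$ be the least odd integer that is at least $T/(Pq)$. Since $T/P\ge h^{3/2}$, we have $h\le N\le3T/(Pq)$.

Every block uses $N$ pieces, and each round has budget $2Nq\,3^h$. A piece of rank $j$ then lasts $q3^{j-1}$, and all runs and pieces start and end at integer times. We issue one task per unit of time. Since $P\ge12D\ge6\cdot3^h$, a round lasts at most $T$. So complete rounds fill at least $T/2$ steps, and we pad the rest with zero tasks. Our offline players move at most $T/(Nq)\le P$ in total.

With $\mathrm i=\sqrt{-1}$, define
\[
c(t,x):=\frac12+\frac14\,\mathrm{Im}\prod_B\big(1+\mathrm is\,\xi_B(t)\sigma_B(x)\big).
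\]
At most $h$ factors differ from $1$, so the product has modulus at most $\sqrt e<2$, and $c(t,x)\in[0,1]$. Expanding the product from the highest rank down gives the hypothesis of Lemma~\ref{lem:online}, with equality, for
\[
m=\frac12,\qquad W_B=\frac s4\,\mathrm{Re}\prod_{B'\supsetneq B}\big(1+\mathrm is\,\xi_{B'}\sigma_{B'}(x)\big)\quad(x\in B).
\]
Indeed $|W_B|\le s/2$ and $sq\le1$. Thus every algorithm pays at least $1/2$ per step of a round, on average.

The offline player chooses the left side of $B$ if $\sum_i\xi_{B,i}<0$, and the right side otherwise. During any piece of a block $B$ on its path, the value $\xi_B\sigma_B$ at its position has mean $-\chi$, conditionally on the signs of higher rank. Here, by the second and fourth moments,
\[
\chi:=\frac1N\,\E\Big|\sum_{i=1}^N\xi_{B,i}\Big|\in\Big[\frac1{\sqrt{3N}},\frac1{\sqrt N}\Big].
\]
Let $J(t)$ be the number of blocks on its path that are in their windows at time $t$. This number is deterministic, and its average over a round is $h/6$. The expected cost at the offline position is
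\[
\frac12+\frac14\,\mathrm{Im}\,(1-\mathrm is\chi)^{J(t)}\le\frac12-\frac14\sin\big(J(t)\arctan(s\chi)\big)\le\frac12-\frac18J(t)s\chi,
\]
where we used $J(t)s\chi\le\sqrt{h/N}\le1$. The expected regret is therefore
\[
\Omega(Ths\chi)=\Omega\big(T\sqrt{h/N}\big)=\Omega\big(h^{3/4}\sqrt{TP}\big).\qedhere
\]
\end{proof}

\end{document}
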